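\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\env}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}

\title[Global solutions of supercritical NLS]{A dense set of global smooth solutions for energy-supercritical Schr\"odinger equations}
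\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the defocusing Schr\"odinger equation on $\R^d$, $d\geq3$, with any sufficiently large odd power. This equation is energy-supercritical. We prove that the Schwartz data whose solution is global, smooth and scatters in both time directions are dense in $L^2$, and in $H^s$ for small $s>0$. There is no assumption of size or symmetry. In particular, the equation is almost surely globally well-posed for a probability measure with full support in $H^s$. The solutions are obtained by adding to the datum many thin, randomly placed waves, which together act as a nonlinear damping.
\end{abstract}

\keywords{Nonlinear Schr\"odinger equation, supercritical equation, random data, global solutions, harmonic oscillator}
\maketitle

\section{Introduction}

We study the defocusing equation
\begin{equation}\label{nls}
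i\partial_tu+\Delta u=|u|^{p-1}u,\qquad u(0)=\varphi,\qquad (t,x)\in\R\times\R^d,
\end{equation}
together with its version with a harmonic potential
\begin{equation}\label{nlsH}
i\partial_tu-Hu=b(t)|u|^{p-1}u,\qquad (t,x)\in I\times\R^d .
\end{equation}
Here $d\geq3$, $p$ is an odd integer, $H=-\Delta+|x|^2$ and $I=[-\frac\pi4,\frac\pi4]$. The coefficient $b$ is subject to the following condition.

\begin{assumption}\label{ass}
We have $b=\beta^{p-1}$, where $\beta\in\mathcal C^1(I;[0,1])$ is even, nonincreasing on $[0,\frac\pi4]$, and $(\cos2t)^{d/2}\lesssim\beta(t)\lesssim\cos2t$.
\end{assumption}

We set $F(u)=|u|^{p-1}u$, and we denote by $\HH^s$ the space with norm $\|H^{s/2}u\|_{L^2}$. For $s\geq0$ it is densely embedded in the usual Sobolev space $H^s$, and $\bigcap_s\HH^s$ is the Schwartz class $\Sw$. The scaling exponent of \eqref{nls} is
\[
s_c=\frac d2-\frac2{p-1},
\]
and we are interested in the energy-supercritical case $s_c>1$. The lens transform then identifies \eqref{nls} with \eqref{nlsH} for $\beta=(\cos2t)^{s_c}$.

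\subsection{Known deterministic results}
Each $\varphi\in\Sw$ gives a unique local smooth solution of \eqref{nls}. It also gives a global weak solution of finite energy, see J.~Ginibre and G.~Velo \cite{GV}. When $s_c>1$, the conserved quantities are too weak to continue the smooth solution. In many cases scattering is known if one assumes a bound in $\dot H^{s_c}$, see R.~Killip and M.~Visan \cite{KV}.

J.~Bourgain \cite{Bou} conjectured that smooth solutions are always global. This was disproved by F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS} for some pairs $(d,p)$ with $d\geq5$. K.~Buck, A.~Carballeira, J.~G\'omez-Serrano and J.~Shi \cite{BCGS} have recently obtained blow-up for $(d,p)=(3,27)$, $(4,9)$ and $(5,7)$. Below $s_c$ there is also a loss of regularity near a dense set of data, see R.~Carles and L.~Gassot \cite{CG}.

In the other direction, M.~Beceanu, Q.~Deng, A.~Soffer and Y.~Wu \cite{BDSW} have constructed global solutions with large critical norm. Their data have a special form, for instance radial and outgoing, or carried by thin shells in frequency, and the free evolution is small in suitable space-time norms.

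\subsection{Random initial conditions}
Since not all solutions are global, one asks whether many of them are. N.~Burq and N.~Tzvetkov \cite{BT} proposed to solve supercritical equations almost surely, for measures whose support is the whole phase space. L.~Thomann \cite{Th} carried this out locally in time, slightly below the deterministic threshold, for Schr\"odinger equations on $\R^d$ with or without a confining potential.

Global results for large random data were later obtained when $s_c\leq1$, see for example \cite{BTT,DLM}. For $s_c>1$, the global results on $\R^d$ of A.~Poiret, D.~Robert and L.~Thomann \cite{PRT} and of \'A.~B\'enyi, T.~Oh and O.~Pocovnicu \cite{BOP} are perturbations of the free flow. On the torus, M.~Sy \cite{Sy} has constructed invariant measures carried by global solutions, but little is known about their support. Finally, the preprint \cite{OAI} shows that for a suitable large power, smooth Gaussian data on $\mathbb T^{12}$ blow up with positive probability.

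These works leave a basic question open. Given an arbitrary large datum, is there a global smooth solution which starts close to it in $L^2$? Any almost sure global theory with full support in $L^2$ requires a positive answer. To our knowledge, no such answer was available for \eqref{nls} for any pair $(d,p)$ with $s_c>1$.

\subsection{Statement of the results}

\subsubsection{The equation without potential}
Let $\G$ be the set of those $\varphi\in\Sw$ for which \eqref{nls} has a solution $u\in\mathcal C(\R;\Sw)$ such that $\e^{-it\Delta}u(t)$ has limits in $\Sw$ as $t\to\pm\infty$.

\begin{theo}\label{thm1}
Let $d\geq3$. There exist $p_0$ and $s_0>0$, depending only on $d$, such that for every odd $p\geq p_0$ and every $0\leq s<s_0$, the set $\G$ is open in $\Sw$ and dense in $\HH^s$ and in $H^s$.

More precisely, for every $\varphi\in\Sw$ there are $\varphi_n\in\G$ which tend to $\varphi$ in $\HH^s$, and whose solutions converge in $L^\infty(\R;H^s)$ to a weak solution $u\in L^\infty(\R;H^1\cap L^{p+1})$ of \eqref{nls}.
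\end{theo}

Thus any singularity, whatever its nature, can be avoided by an arbitrarily small change of the datum in $H^s$. The equation itself is not modified.

\begin{coro}\label{coro}
For $d,p,s$ as above, there is a random variable $\varphi^\omega$ whose law has full support in $H^s$, and which belongs almost surely to $\G$. Any finite family of its Hermite coefficients has a density.
\end{coro}

\begin{rema}
We have not optimised $p_0$ and $s_0$, and the proof does not reach small supercritical powers. The energy of $\varphi_n$ is not controlled, so density in the energy space remains open. The law in Corollary \ref{coro} is not Gaussian.
\end{rema}

\subsubsection{The equation with harmonic potential}
Theorem \ref{thm1} will follow from the next statement.

\begin{theo}\label{thm2}
Let $d,p,s$ be as in Theorem \ref{thm1} and let $b$ satisfy Assumption \ref{ass}. For every $\varphi\in\Sw$ there are solutions $u_n\in\mathcal C(I;\Sw)$ of \eqref{nlsH} which converge in $\mathcal C(I;\HH^s)$ to a weak solution $u$ such that $u(0)=\varphi$ and
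\[
\sup_{t\in I}\Big(\|u(t)\|_{\HH^1}^2+\int b(t)|u(t)|^{p+1}dx\Big)<\infty.
\]
\end{theo}

One may take $b=1$ on any compact interval inside $(-\frac\pi4,\frac\pi4)$. On such an interval the result therefore applies to the autonomous equation.

\subsubsection{From approximate to exact solutions}
The main step is a shadowing theorem. It only asks for a residual which is polynomially small in $L^1$, whereas Gronwall's lemma would need an exponentially small one.

\begin{theo}\label{thm3}
There are integers $k,\nu,p_1$, depending only on $d$, such that the following holds for odd $p\geq p_1$, under Assumption \ref{ass}, and for $\Lambda\geq\Lambda_0(d,p,\beta)$. Let $v\in\mathcal C(I;\Sw)$ be supported in $\{|x|\leq\Lambda\}$, and set
\[
f=(i\partial_t-H)v-bF(v).
\]
Assume that $v$ and $f$ are $\mathcal C^1$ with values in $\Sw$ on each half of $I$, and that
\begin{gather}
\|v\|_{\HH^k}+\|\partial_tv\|_{\HH^k}+\|f\|_{\HH^k}+\|\partial_tf\|_{\HH^k}\leq\Lambda,\qquad b|v|^{p-1}\leq\Lambda,\label{H1}\\
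\|f(t)\|_{\HH^k}\leq\Lambda^{-\nu}\quad\text{when }|t|\geq\tfrac\pi4-\Lambda^{-2}.\label{H2}
\end{gather}
Then \eqref{nlsH} has a solution $u\in\mathcal C(I;\Sw)$ such that
\begin{equation}\label{C1}
\big\|(u-v)(-\tfrac\pi4)\big\|_{L^2}^2\lesssim\Lambda^{\frac{2\nu}{p-1}}\,[f],\qquad
[f]:=\Big\|\frac f{\beta+\Lambda^{-d}}\Big\|_{L^1(I\times\R^d)}+\Lambda^{-1},
\end{equation}
and, for all $t\in I$,
\begin{equation}\label{C2}
|\la u(t)-v(t),v(t)\ra|\leq\Lambda^{-1},\qquad\|u(t)\|_{\HH^1}\leq\Lambda^{2\nu}.
\end{equation}
\end{theo}

Let us describe the mechanism. Consider a wave of frequency $N$ which focuses on a sheet of thickness $N^{-1}$, with amplitude a small multiple of $A=N^{2/(p-1)}$. Per unit area, its mass is of order $A^2/N$, and its self-interaction gives an impulse of order $A/N$ to the low frequencies. A cloud of such sheets can therefore imitate a force $f$, at a cost $A\|f\|_{L^1}$ in mass. For large $p$, the factor $A$ is a very small power of $N$. The sheets are placed at random, so that they do not focus again. Their amplitudes are then adjusted by a topological fixed point argument, which cancels the instability of $v$.

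We apply this to a solution $v$ of a regularised equation, which is damped where $b|v|^{p-1}$ exceeds a large level $M$. Each unit of absorbed mass takes away about $M$ units of energy. Hence the damping is a force of size $O(1/M)$ in $L^1$, which is small enough.

Several ingredients have a history. High frequencies are used to create a low frequency force by M.~Christ \cite{Ch} for weak solutions of NLS, in control theory \cite{AS,Sa}, and, with concentrated building blocks, in convex integration \cite{BV}. M.~Coiculescu and S.~Palasek \cite{CP} encode such interactions in the initial datum for the Navier--Stokes equations. The description of a focus by a scattering solution goes back to R.~Carles \cite{Ca}, and modified energies for nonlinear damping appear in \cite{ACS}. Note also that the heuristic cost $N^{2s}A$ in $H^s$ tends to zero exactly below the probabilistic exponent $-\frac1{p-1}$ of Y.~Deng, A.~Nahmod and H.~Yue \cite{DNY}. It is the smallness of the damping which allows us to reach $s\geq0$.

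\subsection{Notations and plan of the paper}
In the expressions $\Lambda^C$ and $L^C$, the exponent $C$ may vary from line to line, but \emph{it depends only on $d$}, and not on $\nu$ or $p$. Unless otherwise stated, the constants in $\lesssim$ and $O(\cdot)$ may depend on $d,p,\beta$, on the number $\alpha_0$ below and, in Section \ref{sec5}, on $\varphi$. They never depend on $\Lambda$ or $L$. We write $\la x\ra=(1+|x|^2)^{1/2}$, and $\la\cdot,\cdot\ra$ for the scalar product of $L^2$. The Duhamel operator is
\[
\T G(t)=-i\int_{-\pi/4}^t\e^{-i(t-t')H}G(t')\,dt' .
\]

In Section \ref{sec2} we construct the random sheets. Section \ref{sec3} contains the nonlinear estimates. Theorem \ref{thm3} is proved in Section \ref{sec4}, and Theorem \ref{thm2} in Section \ref{sec5}. In Section \ref{sec6} we return to \eqref{nls}. The profile of a sheet is constructed in the Appendix.

\section{Stochastic estimates}\label{sec2}

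In Sections \ref{sec2}--\ref{sec4}, $v$ and $f$ are as in Theorem \ref{thm3}. We set
\[
m=2d,\qquad k=3d+6,\qquad\kappa=2m+20,\qquad N=\Lambda^\nu,\qquad A=N^{\frac2{p-1}}.
\]
The constants are chosen in the following order. First, $\nu$ is so large that $\Lambda^C\leq N^{1/100}$ for the finitely many exponents $C$ which occur in these three sections. Next $p\geq p_1=2\kappa\nu+1$, so that
\begin{equation}\label{plarge}
A^\kappa\leq\Lambda,\qquad\Lambda^{p-3}\geq N^{20}.
\end{equation}
Then $\alpha_0>0$ is small, depending on $d,p,\beta$. Finally $\Lambda$ is large.

\subsection{The profile}
Let $F^\sharp(z,\eps)$ be the sum of the monomials of $F(z+\eps)$ which have degree at least $\kappa$ in $(z,\bar z)$. The parameter $\eps$ will represent the background on which a sheet focuses. Put
\[
\env(\sigma,\eta)=\la\sigma\ra^{-1/2}\big\la\eta/\la\sigma\ra\big\ra^{-2},\qquad(\sigma,\eta)\in\R^2,
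\]
and observe that
\begin{equation}\label{env}
\int\env\,d\eta\lesssim\la\sigma\ra^{1/2},\qquad\int\la\eta\ra^{m+4}\env^\kappa\,d\eta\lesssim\la\sigma\ra^{-5}.
\end{equation}
The following lemma is proved in the Appendix.

\begin{lemm}\label{profile}
There are $\alpha_1>0$, $\psi\in\Sw(\R)$ with $\int\psi=0$, and solutions $\Theta(\sigma,\eta;\alpha,\eps)$ of
\[
i\partial_\sigma\Theta+\partial_\eta^2\Theta=\Phi,\qquad\Phi:=F^\sharp(\Theta,\eps),
\]
which depend smoothly on $\alpha,\eps\in\C$, $|\alpha|,|\eps|\leq\alpha_1$, and have the following properties.

(i) $\Theta=0$ when $\alpha=0$. If $D$ is a derivative of order $\geq0$ with respect to the parameters, then
\begin{gather*}
|D\Theta|\lesssim\env,\qquad\|\e^{-i\sigma\partial_\eta^2}D\Theta\|_{\HH^3(\R)}\lesssim1,\qquad\|D\Phi\|_{\HH^3(\R)}\lesssim\la\sigma\ra^{-6},\\
\|D(\e^{-i\sigma\partial_\eta^2}\Theta-\alpha\psi)\|_{\HH^3(\R)}\lesssim\la\sigma\ra^{-2}\quad\text{for }\sigma\leq0.
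\end{gather*}

(ii) Let $J(\alpha,\eps)=\iint\Phi\,d\eta\,d\sigma$. For each small $\alpha_0>0$ there are $\eps_0>0$ and a smooth function $\mathfrak c(g,\eps)$ on $\C\times\{|\eps|\leq\eps_0\}$, bounded by $\alpha_0$ and vanishing for $g$ outside a compact subset of $\C\setminus\{0\}$, such that
\begin{equation}\label{layer}
\int_0^\infty J\big(\mathfrak c(g/\lambda,\eps),\eps\big)\,d\lambda=g\qquad\text{for all }g\in\C.
\end{equation}
\end{lemm}

\subsection{The force}
Equip
\[
\Xi=\{1,2\}\times[N^{-1},\Lambda^2]\times[-\Lambda^2,\Lambda^2]
\]
with the product of the counting and Lebesgue measures, and set
\begin{equation}\label{tau}
\tau=\frac A{N|\Xi|},\qquad\text{so that}\quad\Lambda^{-4}\lesssim N\tau\leq1.
\end{equation}
Choose $T\in\tau\mathbb N$ with $\frac12\Lambda^{-2}\leq\frac\pi4-T\leq\Lambda^{-2}$. Divide $[-T,T]$ into disjoint intervals $I_j$ of length $\tau$, with centres $t_j$, and write $\beta_j=\beta(t_j)$. On $[-T,T]$ we have $\beta\gtrsim\Lambda^{-d}$, and elsewhere $\beta\lesssim\Lambda^{-2}$.

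Let $\theta\in\mathcal C_c^\infty(\R^d;[0,1])$ be equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. Define
\[
\chi_0=\one_{|t|\leq T}\,\theta\Big(\frac x\Lambda\Big),\qquad\chi_l=\one_{|t|\leq T}\,\theta\Big(\frac x{2^l\Lambda^2}\Big),\quad l=1,2,3.
\]
The construction depends on a small correction $\zeta$ of $v$, which will be determined in Section \ref{sec4}. Let $Q=[-T,T]\times[-16\Lambda^2,16\Lambda^2]^d$, $\ell=m+24(d+1)$ and
\[
\Z=\big\{\zeta:\ \|\zeta\|_{W^{\ell,\infty}(Q)}\leq N^{-1/20}\big\}.
\]
This is a compact convex subset of $\mathcal C^m(Q)$. For $\zeta\in\Z$ we put
\[
w=v+\chi_3\zeta,\qquad g=\one_{|t|\leq T}f-\chi_0\,b\big(F(w)-F(v)\big).
\]
Then
\begin{equation}\label{eqv}
(i\partial_t-H)v=bF(w)+g+r,\qquad\sup_t\|r(t)\|_{\HH^{m+1}}\lesssim N^{-1},
\end{equation}
where $r=\one_{|t|>T}f-(1-\chi_0)bF(\chi_3\zeta)$, and where we used \eqref{H2}.

The function $g$ is supported in $\{|x|\leq2\Lambda\}$, and $|g-f|\lesssim\Lambda N^{-1/20}$ on $[-T,T]$. Since $bF(w)=|\beta w|^{p-1}w$ and $|\beta w|^{p-1}\lesssim\Lambda$, the derivatives of $g$ of order at most $m+4$ in $x$ and at most one in $t$ are $O(\Lambda^C)$ on each $I_j$. The exponent does not depend on $p$, because the undifferentiated factors $\beta w$ contribute $O(\Lambda)$ altogether.

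We split $\beta g$ into two functions without zeros. For $|t|\leq T$, let
\[
\varpi=\Lambda^{-3d-1}\e^{-\la x/\Lambda\ra},\qquad B=2\big(|\beta g|^2+\varpi^2\big)^{1/2},\qquad g_1=\beta g+B,\qquad g_2=-B.
\]
Then $g_1+g_2=\beta g$ and $|g_1|\sim|g_2|=B\lesssim|\beta f|+\varpi$. For $\iota\in\{1,2\}$ and $\lambda>0$, define
\[
\eps(t,x)=\beta w/A,\qquad c_{\iota,\lambda}(t,x)=\mathfrak c(g_\iota/\lambda,\eps).
\]
This makes sense, because $|\eps|\lesssim(\Lambda/N^2)^{1/(p-1)}$ tends to $0$ as $\Lambda\to\infty$.

On the support of $g$ we have $\varpi\gtrsim\Lambda^{-C}$. Hence $|\partial_x^\mu g_\iota|\lesssim\Lambda^CB$ everywhere, for $|\mu|\leq m+4$. As $B\sim\lambda$ on the support of $c_{\iota,\lambda}$, there is $C_0=C_0(d)\geq2$ such that, uniformly in $\lambda$ and $\zeta$,
\begin{equation}\label{derc}
|\partial_x^\mu c_{\iota,\lambda}|+|\partial_x^\mu\eps|\lesssim\Lambda^{C_0-1},\qquad|\mu|\leq m+4.
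\end{equation}
Differentiating along segments of $\Z$, we see in the same way that $\zeta\mapsto(c_{\iota,\lambda},\eps)(t)$ is Lipschitz for the $\mathcal C^m$ norms, with constant $O(\Lambda^C)$. Moreover
\begin{equation}\label{suppc}
c_{\iota,\lambda}\neq0\quad\Longrightarrow\quad\lambda\lesssim|\beta f|+\varpi .
\end{equation}
Thus $c_{\iota,\lambda}$ vanishes for $\lambda\geq\Lambda^2$, and is supported in $\{|x|\lesssim\Lambda\log(2+1/\lambda)\}$. For $\lambda\geq N^{-1}$ this set lies in $\{|x|\leq\Lambda^2\}$.

\subsection{Function spaces}
Write $x=(y,x')\in\R\times\R^{d-1}$ and $H=H_y+H'$. Let $\A$ be the space $\HH^m(\R^{d-1})$ with the Hilbert norm
\[
\|h\|_\A=\|(1+\Lambda^{-2C_0}H')^{m/2}h\|_{L^2}\sim\sum_{|\mu|+|\mu'|\leq m}\Lambda^{-C_0(|\mu|+|\mu'|)}\|x'^{\mu}\partial^{\mu'}h\|_{L^2}.
\]
Let $\|h\|_\M$ be the norm of the multiplication by $h$ on $\A$. It is submultiplicative and invariant under conjugation. By the Leibniz rule, and since $\HH^m(\R^{d-1})$ is an algebra,
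\begin{equation}\label{mult}
\|h\|_{L^\infty}\leq\|h\|_\M\lesssim\sum_{|\mu|\leq m}\Lambda^{-C_0|\mu|}\|\partial^\mu h\|_{L^\infty},\qquad\|h\|_\M\lesssim\Lambda^C\|h\|_\A.
\end{equation}
Conversely, $\|h\|_\A\lesssim\Lambda^C\|h\|_\M$ if $h$ is supported in $\{|x'|\lesssim\Lambda^2\}$. From \eqref{H1} and \eqref{mult} we get $\|\chi_l\|_\M\lesssim1$ and
\begin{equation}\label{wM}
\|\beta w(t,y)\|_\M^{p-1}\lesssim\Lambda,\qquad\|\beta w(t,y)\|_\M\lesssim\Lambda^{-1}\quad\text{if }|t|>T.
\end{equation}

We write $L^q\A=L^q(\R_y;\A)$, $\HH^1\A=\HH^1(\R_y;\A)$ and
\[
\|z\|_X=\sup_{t\in I,\ y\in\R}\|z(t,y,\cdot)\|_\A .
\]
The embeddings $\HH^{m+1}(\R^d)\subset\HH^1\A\subset L^1\A\cap L^\infty\A$ hold uniformly in $\Lambda$. The group $\e^{-itH}$ is unitary on $L^2\A$ and on $\HH^1\A$. For $0<|t|<\frac\pi2$ its kernel is given by Mehler's formula
\begin{equation}\label{mehler}
(2\pi i\sin2t)^{-d/2}\exp\Big(i\,\frac{(|x|^2+|\tilde x|^2)\cos2t-2x\cdot\tilde x}{2\sin2t}\Big).
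\end{equation}
Using this formula in dimension one, and the unitarity of $\e^{-itH'}$ on $\A$, we obtain
\begin{equation}\label{disp}
\|\e^{-itH}h\|_{L^\infty\A}\lesssim|\sin2t|^{-1/2}\|h\|_{L^1\A}.
\end{equation}
We shall also use that
\begin{equation}\label{sin}
|\sin2(t-t')|\gtrsim\Lambda^{-2}|t-t'|\qquad\text{for }t\in I,\ |t'|\leq T.
\end{equation}

\subsection{The random sheets}
Let $(\iota_j,\lambda_j,y_j)$ be independent and uniformly distributed in $\Xi$. Put
\[
c_j(x')=c_{\iota_j,\lambda_j}(t_j,y_j,x'),\qquad\eps_j(x')=\eps(t_j,y_j,x').
\]
In the variables $\sigma=N^2(t-t_j)$ and $\eta=N(y-y_j)$, define
\begin{gather*}
U_j=\one_{I_j}(t)\,\frac A{\beta_j}\,\Theta(\sigma,\eta;c_j,\eps_j),\qquad G_j=\one_{I_j}(t)\,\frac{A^p}{\beta_j}\,\Phi(\sigma,\eta;c_j,\eps_j),\\
\psi_j=\frac A{\beta_j}\,\psi(\eta)\,c_j,\qquad W_j=\e^{-i(t-t_j)H}\psi_j+\T G_j.
\end{gather*}
The functions $U_j$, $G_j$, $\psi_j$ vanish for $|x'|>\Lambda^2$. On $I_j$ we have $|\sigma|\leq N$, and $(i\partial_t+\partial_y^2)U_j=G_j$ because $A^{p-1}=N^2$. Finally we set
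\[
U=\sum_jU_j,\qquad G=\sum_jG_j,\qquad W=\sum_jW_j-\T g,
\]
so that
\begin{equation}\label{eqW}
(i\partial_t-H)W=G-g.
\end{equation}
The aim of this section is the following result.

\begin{prop}\label{propW}
With probability at least $\frac12$ we have, simultaneously for all $\zeta\in\Z$,
\[
\|W-U\|_X\lesssim N^{-1/8},\qquad\|W(-\tfrac\pi4)\|_{L^2}^2\lesssim A\,[f].
\]
\end{prop}

We begin with a single sheet. Let $\gamma_j(t)=\one_{I_j}(t)N\la\sigma\ra^{-2}$. By a change of variables,
\begin{equation}\label{gammaj}
\int|t-t'|^{-1/2}\gamma_j(t')\,dt'\lesssim\la N^2(t-t_j)\ra^{-1/2}.
\end{equation}

\begin{lemm}\label{onesheet}
For all values of the random variables and all $\zeta\in\Z$, the following hold.

(a) $\|\beta U_j(t,y)\|_\M\lesssim\alpha_0A\,\env(\sigma,\eta)$, with a constant independent of $\alpha_0$.

(b) $\|W_j(t)-U_j(t)\|_{L^\infty\A}\lesssim\Lambda^CN^{-1/2}$ for $t\in I_j$.

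(c) $\|W_j(t)\|_{L^\infty\A}\lesssim\Lambda^CN^{-1}|t-t_j|^{-1/2}$ for $t\notin I_j$.

(d) $\|W_j(t)\|_{L^2\A}+\|U_j(t)\|_{L^2\A}\lesssim\Lambda^CN^{-1/2}$.

(e) The $X$ norms of $\partial_tW_j$, $\partial_yW_j$ and $yW_j$ are $O(\Lambda^CN^3)$. The maps $\zeta\mapsto W_j(t)$ and $\zeta\mapsto G_j(t)$ are Lipschitz from $\mathcal C^m(Q)$ to $\HH^1\A$, with constant $O(\Lambda^CN^3)$.
\end{lemm}

\begin{proof}
We use Lemma \ref{profile}(i), the bound \eqref{derc} and the chain rule throughout. Recall that $A/\beta_j\lesssim\Lambda^C$.

(a) We have $|\Theta|\lesssim|\alpha|\env$, and $\beta\sim\beta_j$ on $I_j$. By \eqref{mult}, the derivatives in $x'$ contribute $O(\Lambda^{-1}\env)$ to the $\M$ norm of $\Theta(\sigma,\eta;c_j,\eps_j)$. This is at most $\alpha_0\env$ for large $\Lambda$.

(b) Let $U_j^0=\e^{i(t-t_j)\partial_y^2}\psi_j$. We have $\|\eta^l\partial_\eta^{l'}D\Theta\|_{L^2_\eta}\lesssim\la\sigma\ra^l$ for $l+l'\leq3$. Since $y=y_j+\eta/N$ and $|\sigma|\leq N$, it follows that on $I_j$
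\[
\|(y^2+H')U_j\|_{\HH^1\A}+\|(y^2+H')U_j^0\|_{\HH^1\A}\lesssim\Lambda^CN^{1/2}.
\]
Consider the left endpoint of $I_j$, where $\sigma=-N^2\tau/2$ and $\T G_j=0$. There, in $\HH^1\A$, Duhamel's formula gives $W_j-U_j^0=O(\Lambda^CN^{1/2}\tau)$, and the last bound of Lemma \ref{profile}(i) gives $U_j-U_j^0=O(\Lambda^CN^{1/2}(N^2\tau)^{-2})$. On $I_j$ we have $(i\partial_t-H)(W_j-U_j)=(y^2+H')U_j$. We conclude by Duhamel's formula and \eqref{tau}.

(c) We have $\|\psi_j\|_{L^1\A}\lesssim\Lambda^CN^{-1}$ and, by \eqref{env}, $\|G_j(t)\|_{L^1\A}\lesssim\Lambda^C\gamma_j(t)$. Apply \eqref{disp}, \eqref{sin} and \eqref{gammaj}.

(d), (e) By scaling, $\|\psi_j\|+\int\|G_j\|dt$ is $O(\Lambda^CN^{-1/2})$ for the norm of $L^2\A$, and so is $\|U_j(t)\|_{L^2\A}$. The same quantity is $O(\Lambda^CN^{5/2})$ for the norm of $\HH^3(\R;\HH^{m+2}(\R^{d-1}))$. The group $\e^{-itH}$ preserves both norms. We also have $i\partial_tW_j=HW_j+G_j$ and $\|G_j(t)\|_{\HH^1\A}\lesssim\Lambda^CN^{5/2}$. This proves the bounds on the norms. The Lipschitz bounds follow in the same way from the Lipschitz dependence of $(c_j,\eps_j)$ on $\zeta$.
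\end{proof}

On average, the sheets produce the force $g$.

\begin{lemm}\label{mean}
For each fixed $\zeta\in\Z$ we have $\|\E W\|_X+\sup_j\|\E W_j\|_X\lesssim\Lambda^CN^{-1}$.
\end{lemm}

\begin{proof}
The integral in $y_j$ may be extended to $\R$, in view of the support of $c_{\iota,\lambda}$. We substitute $y_j=y-\eta/N$ and use \eqref{tau}. This gives
\begin{align*}
\E\psi_j&=\frac\tau{\beta_j}\sum_\iota\int_{1/N}^\infty\int_\R\psi(\eta)\,c_{\iota,\lambda}\,d\eta\,d\lambda,\\
\E G_j&=\one_{I_j}\frac{N^2\tau}{\beta_j}\sum_\iota\int_{1/N}^\infty\int_\R\Phi(\sigma,\eta;c_{\iota,\lambda},\eps)\,d\eta\,d\lambda,
\end{align*}
where $c_{\iota,\lambda}$ and $\eps$ are evaluated at $(t_j,y-\eta/N,x')$.

If $h$ is supported in $\{|x|\leq\Lambda^2\}$, a translation by $\eta/N$ changes it by $O(\Lambda^CN^{-1}\la\eta\ra^{m+4}\|h\|_{\mathcal C^{m+4}})$ in $\HH^{m+3}$. Since $\int\psi=0$, we get
\[
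\|\E\psi_j\|_{\HH^{m+3}}\lesssim\Lambda^C\tau/N.
\]
The $\mathcal C^{m+4}_x$ norm of $\Phi(\sigma,\eta;c_{\iota,\lambda},\eps)$ is $O(\Lambda^C\env^\kappa)$. Since $dt=N^{-2}d\sigma$, \eqref{env} yields
\begin{equation}\label{EG1}
\int_{I_j}\|\E G_j\|_{\HH^{m+3}}\,dt\lesssim\Lambda^C\tau.
\end{equation}
These two bounds give the estimate of $\E W_j$.

In $\int_{I_j}\E G_j\,dt$ we now remove the translation by $\eta/N$, extend the integral in $\sigma$ to $\R$, and extend the integral in $\lambda$ down to $0$. By \eqref{env} and \eqref{suppc}, each operation produces an error $O(\Lambda^C\tau/N)$ in $\HH^{m+3}$. By \eqref{layer}, what remains is $\tau\beta_j^{-1}(g_1+g_2)(t_j)=\tau g(t_j)$. Therefore
\begin{equation}\label{EG2}
\Big\|\int_{I_j}(\E G_j-g)\,dt\Big\|_{\HH^{m+3}}\lesssim\Lambda^C\tau/N.
\end{equation}
For $t\in I_j$, the operator $\e^{itH}-\e^{it_jH}$ has norm at most $\tau$ from $\HH^{m+3}$ to $\HH^{m+1}$. By \eqref{EG1} and \eqref{EG2}, each complete interval $I_j$ contributes $O(\Lambda^C\tau/N)$ to the $\HH^{m+1}$ norm of $\T(\E G-g)(t)$. The incomplete one contributes $O(\Lambda^C\tau)$. There are $O(1/\tau)$ intervals, and the lemma follows.
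\end{proof}

\begin{proof}[Proof of Proposition \ref{propW}]
We use two classical facts.

First, let $X_j$ be independent centred random variables in a Hilbert space, with $\|X_j\|\leq\varrho_j$ and $\varrho^2=\sum\varrho_j^2$. Then $\E\|\sum X_j\|\leq\varrho$, and the bounded differences inequality \cite{McD} gives, for $\xi>0$,
\begin{equation}\label{mcd}
\mathbb P\Big(\Big\|\sum X_j\Big\|\geq\varrho+\xi\Big)\leq\e^{-\xi^2/(2\varrho^2)}.
\end{equation}
Second, the unit ball of $W^{l,\infty}([0,1]^{d+1})$ can be covered by $\exp(O(\xi^{-(d+1)/l}))$ balls of radius $\xi<1$ for the uniform norm \cite{KT}.

\smallskip
$\bullet$ \emph{The first estimate.} Let
\[
R(t,y;\zeta)=\sum_{j:\ t\notin I_j}(W_j-\E W_j)(t,y)\in\A.
\]
By Lemma \ref{onesheet}(b) and Lemma \ref{mean}, $\|W-U-R\|_X\lesssim\Lambda^CN^{-1/2}$. For fixed $(t,y,\zeta)$, Lemma \ref{onesheet}(c) allows us to apply \eqref{mcd} with
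\[
\varrho^2\lesssim\Lambda^CN^{-2}\sum_{j:\ t\notin I_j}|t-t_j|^{-1}\lesssim\Lambda^CN^{-1}.
\]
Hence $\|R(t,y;\zeta)\|_\A\leq N^{-1/8}$, except with probability at most $\exp(-N^{1/2})$.

By Lemma \ref{onesheet}(e), $\|R\|_\A\leq N^{-1}$ when $|y|\geq N^6$. Moreover, $R$ is $N^5$-Lipschitz in $(t,y,\zeta)$ when $t$ stays in one $I_j$, or in one component of $I\setminus[-T,T]$. It thus suffices to control $R$ on nets of mesh $N^{-6}$ in these regions.

The nets in $(t,y)$ have $O(N^{20})$ points altogether. For $\Z$, we apply the covering bound with $l=24(d+1)$ to each derivative of $\zeta$ of order at most $m$, on each of $O(\Lambda^{2d})$ boxes of size about one. This gives a net for the $\mathcal C^m$ norm with $\exp(O(\Lambda^CN^{1/4}))$ points. By a union bound, the first estimate holds for all $\zeta$ with probability tending to $1$ as $\Lambda\to\infty$.

\smallskip
$\bullet$ \emph{The second estimate.} We have $\|W(-\frac\pi4)\|_{L^2}=\|\sum_j\e^{it_jH}\psi_j\|_{L^2}$. In dimension one, the derivative in $\tilde y$ of the kernel \eqref{mehler} is $O((|y|+|\tilde y|)|\sin2t|^{-3/2})$. Since $\int\psi=0$, we deduce for $j\neq j'$ that
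\[
|\la\e^{it_jH}\psi_j,\e^{it_{j'}H}\psi_{j'}\ra|\lesssim\Lambda^CN^{-3}|t_j-t_{j'}|^{-3/2}.
\]
The sum of these terms is $O(\Lambda^CN^{-3}\tau^{-5/2})=O(\Lambda^CN^{-1/2})$.

For the diagonal terms, \eqref{suppc} gives $\|\psi_j\|_{L^2}^2\lesssim A^2N^{-1}\beta_j^{-2}Y_j$, where $Y_j$ is the measure of the set
\[
\big\{x':\ \lambda_j\lesssim(|\beta f|+\varpi)(t_j,y_j,x')\big\}.
\]
The variable $Y_j$ does not depend on $\zeta$, and $\E Y_j\lesssim|\Xi|^{-1}(\beta_j\|f(t_j)\|_{L^1}+\Lambda^{-2d-1})$. Therefore
\[
\E\sum_j\frac{A^2Y_j}{N\beta_j^2}\lesssim A\sum_j\tau\Big(\frac{\|f(t_j)\|_{L^1}}{\beta_j+\Lambda^{-d}}+\Lambda^{-1}\Big)\lesssim A\,[f],
\]
since the error in the Riemann sum is $O(\Lambda^C\tau)$. By Markov's inequality, the second estimate holds for all $\zeta$ with probability at least $\frac34$.
\end{proof}

From now on we fix values of the random variables for which the conclusions of Proposition \ref{propW} hold.

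\section{Deterministic estimates}\label{sec3}

We shall look for a solution of the form $u=w+W+z$, and we set
\[
\NN(z)=bF(w+W+z)-bF(w)-G-r.
\]
Let $\mathcal B_0$ be the set of measurable functions $z$ such that
\[
\|z\|_X\leq N^{-1/10},\qquad\sup_t\|z(t)\|_{L^2\A}\leq N^3.
\]
Put $\rho=W-U$. Then $\pm\rho\in\mathcal B_0$, by Proposition \ref{propW} and Lemma \ref{onesheet}(d). By \eqref{mult}, every $z\in\mathcal B_0$ satisfies $\|z(t,y)\|_\M\leq\Lambda^{-1}$.

Let $\gamma=\sum_j\gamma_j$. We sum \eqref{gammaj} over $j$, and use \eqref{tau} and \eqref{sin}. For $t\in I$ and $\delta\geq\tau$, this gives
\begin{equation}\label{kato}
\int_{|t-t'|\leq\delta}\frac{\gamma(t')\,dt'}{|t-t'|^{1/2}}\lesssim1+\Lambda^4\delta^{1/2},\qquad\int_I\frac{\gamma(t')\,dt'}{|\sin2(t-t')|^{1/2}}\lesssim\Lambda^5.
\end{equation}

\begin{lemm}\label{nonlin}
Let $\zeta\in\Z$ and $z,\tilde z\in\mathcal B_0$. At each time $t\in I$ we have
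\begin{align}
\|\chi_1(\NN(z)-\NN(\tilde z))\|_{L^1\A}&\lesssim\big(\Lambda^3+\alpha_0^{p-1}\gamma(t)\big)\|\chi_2(z-\tilde z)\|_X,\label{N1}\\
\|(1-\chi_1)(\NN(z)-\NN(\tilde z))\|_{L^1\A}&\lesssim N^{-1}\|z-\tilde z\|_X,\label{N2}\\
\|\NN(0)\|_{L^1\A}&\lesssim\Lambda^CN^{-1/8}(1+\gamma(t)),\label{N3}\\
\|\NN(z)\|_{L^2\A}&\lesssim\Lambda^CN^2.\label{N4}
\end{align}
The constant in \eqref{N1} does not depend on $\alpha_0$.
\end{lemm}

\begin{proof}
We can write
\begin{equation}\label{diff}
bF(h_1)-bF(h_2)=P_1\,(h_1-h_2)+P_2\,\overline{(h_1-h_2)},
\end{equation}
where $P_1,P_2$ are homogeneous polynomials of degree $p-1$ in $\beta h_1$, $\beta h_2$ and their conjugates.

$\bullet$ \emph{Proof of \eqref{N1}.} For $t\in I_j$, \eqref{wM} and Lemma \ref{onesheet}(a) give
\begin{equation}\label{pot}
\|\beta(w+U+\rho+z)\|_\M^{p-1}\lesssim\Lambda+\alpha_0^{p-1}N^2\env^{p-1}.
\end{equation}
By \eqref{env}, the integral of the right-hand side over $|y|\leq4\Lambda^2$ is $O(\Lambda^3+\alpha_0^{p-1}\gamma_j)$. We conclude with \eqref{diff} and $\chi_1=\chi_1\chi_2$.

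$\bullet$ \emph{Proof of \eqref{N2}.} Let
\[
h=w+W-\one_{|t|\leq T}\,v-\one_{|y|\leq3\Lambda^2/2}\,U.
\]
The last two terms are supported in $\{\chi_1=1\}$, so we may replace $w+W$ by $h$ in \eqref{N2}. If $|y|>3\Lambda^2/2$ and $t\in I_j$, then $|\eta|\geq N\geq|\sigma|$, whence $\env\lesssim N^{-1/2}$. Together with \eqref{wM}, this shows that
\begin{equation}\label{outer}
\|\beta(h+z)\|_\M\lesssim\Lambda^{-1},\qquad\|h+z\|_{L^2\A}\lesssim N^3.
\end{equation}
By \eqref{mult} and \eqref{plarge},
\[
\int\|\beta(h+z)\|_\M^{p-1}dy\lesssim\Lambda^{-(p-3)}\Lambda^CN^6\leq N^{-1}.
\]
We conclude again with \eqref{diff}.

$\bullet$ \emph{Proof of \eqref{N3}.} The difference $\NN(0)-\NN(-\rho)$ is controlled by \eqref{N1}, \eqref{N2} and Proposition \ref{propW}. Next,
\[
\NN(-\rho)=b\big[F(w+U)-F(w)-F^\sharp(U,w)\big]+\big[bF^\sharp(U,w)-G\big]-r.
\]
The term $r$ is controlled by \eqref{eqv}. The other two terms vanish unless $|x'|\leq\Lambda^2$ and $t$ belongs to some $I_j$. It is therefore enough to estimate their $\M$ norms.

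Each monomial of the first term has at least one and fewer than $\kappa$ factors $U$ or $\bar U$. By \eqref{wM}, its $\M$ norm is $O(\beta^{-1}\Lambda A^\kappa\env)=O(\Lambda^C\env)$. By \eqref{env}, the integral in $y$ is $O(\Lambda^CN^{-1}\la\sigma\ra^{1/2})=O(\Lambda^CN^{-1/2})$.

By homogeneity, the second term equals
\[
A^p\Big[\frac1\beta F^\sharp\Big(\frac\beta{\beta_j}\Theta,\eps(t,x)\Big)-\frac1{\beta_j}F^\sharp(\Theta,\eps_j)\Big].
\]
We have $|\beta/\beta_j-1|\lesssim\Lambda^C/N$, $\|\eps\|_\M\lesssim1$ and $\|\eps(t,y)-\eps_j\|_\M\lesssim\Lambda\la\eta\ra/N$. The $\M$ norm of this term is thus $O(\Lambda^CN\la\eta\ra\env^\kappa)$. Its integral in $y$ is $O(\Lambda^C\gamma_j/N)$.

$\bullet$ \emph{Proof of \eqref{N4}.} We estimate $\chi_1bF(w+W+z)$ by \eqref{pot}, and $(1-\chi_1)bF(w+W+z)$ by \eqref{outer}. The terms $bF(w)$, $G$ and $r$ are $O(\Lambda^CN^2)$ in $L^2\A$ by their definitions.
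\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec4}

Take $\delta=\Lambda^{-10}$. Let $\theta_0\in\mathcal C_c^\infty((-1,1);[0,1])$ be equal to $1$ on $[-\frac12,\frac12]$. Write $\T=\T_0+\T_1$, where $\T_0$ is obtained by inserting the factor $\theta_0((t-t')/\delta)$ in the integral. The operator $\T_0$ is small, and will be handled by a contraction. The operator $\T_1$ is large but locally smoothing, and its contribution will be absorbed into $\zeta$.

\subsection{The contraction}
Fix $\zeta\in\Z$ and define
\[
\Psi(z)=\T\NN(z)-\chi_3\T_1\big(\chi_1\NN(z)\big),\qquad\|z\|_*=\|\chi_2z\|_X+\Lambda^{-6}\|z\|_X.
\]
Let $\mathcal B$ be the set of measurable $z$ with $\|z\|_*\leq N^{-1/9}$ and $\sup_t\|z\|_{L^2\A}\leq N^3$. It is contained in $\mathcal B_0$, and it is complete for $\|\cdot\|_*$ by Fatou's lemma.

Since $\chi_2\chi_3=\chi_2$, we have
\[
\chi_2\Psi(z)=\chi_2\T_0\big(\chi_1\NN(z)\big)+\chi_2\T\big((1-\chi_1)\NN(z)\big).
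\]
By \eqref{disp}, \eqref{kato}, \eqref{N1} and \eqref{N2}, we obtain for $z,\tilde z\in\mathcal B$
\begin{align*}
\|\chi_2(\Psi(z)-\Psi(\tilde z))\|_X&\lesssim(\alpha_0^{p-1}+\Lambda^{-2})\|\chi_2(z-\tilde z)\|_X+N^{-1}\|z-\tilde z\|_X,\\
\|\Psi(z)-\Psi(\tilde z)\|_X&\lesssim\Lambda^5\|\chi_2(z-\tilde z)\|_X+N^{-1}\|z-\tilde z\|_X.
\end{align*}
The constant in front of $\alpha_0^{p-1}$ depends only on $d,p,\beta$. We now fix $\alpha_0$ so small that, for large $\Lambda$,
\[
\|\Psi(z)-\Psi(\tilde z)\|_*\leq\tfrac12\|z-\tilde z\|_*.
\]
By \eqref{N3} and \eqref{kato}, $\|\Psi(0)\|_*\lesssim\Lambda^CN^{-1/8}$, which is at most $\frac12N^{-1/9}$. By \eqref{N4}, $\|\Psi(z)(t)\|_{L^2\A}\leq N^3$. Hence $\Psi$ has a unique fixed point $z_\zeta\in\mathcal B$.

For fixed $z$, Lemma \ref{onesheet}(e) shows that $\NN(z)\in L^\infty(I;L^1\A)$ depends continuously on $\zeta\in\Z$. The contraction is uniform in $\zeta$. Therefore $z_\zeta$ is continuous in $\zeta$ for the norm of $X$, and $\NN(z_\zeta)$ for the norm of $L^\infty(I;L^1\A)$.

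\subsection{The choice of $\zeta$}
Let $\Gamma(\zeta)$ be the restriction of $\T_1(\chi_1\NN(z_\zeta))$ to $Q$. By \eqref{N1} and \eqref{N3},
\[
\|\chi_1\NN(z_\zeta)\|_{L^1(Q)}\lesssim\Lambda^CN^{-1/9}.
\]
By \eqref{mehler} and \eqref{sin}, the kernel of $\T_1$ is smooth on $Q\times Q$, and its derivatives of order at most $\ell$ are $O(\Lambda^C)$. Consequently $\Gamma(\zeta)$ is smooth, and
\[
\|\Gamma(\zeta)\|_{W^{\ell,\infty}(Q)}\lesssim\Lambda^CN^{-1/9}.
\]
Thus $\Gamma$ is a continuous map from $\Z$ to itself. By Schauder's theorem it has a fixed point $\zeta$, which is smooth.

For this $\zeta$ and for $z=z_\zeta$, we have $\chi_3\zeta+z=\T\NN(z)$. Set
\[
u=w+W+z=v+W+\T\NN(z).
\]
By \eqref{eqv}, \eqref{eqW} and the definition of $\NN$,
\[
u=\e^{-i(t+\pi/4)H}(v+W)(-\tfrac\pi4)+\T\big(bF(u)\big).
\]
So $u$ is an exact solution of \eqref{nlsH}.

\subsection{Conclusion}
As $\zeta$ is smooth, each $\psi_j$ is a Schwartz function, and so is $u(-\frac\pi4)$. The function $u$ belongs to $L^\infty(I;L^2\cap L^\infty)$, a class in which solutions are unique by Gronwall's lemma. Hence $u$ coincides with the local Schwartz solution. For every integer $l$ we have the usual tame estimate $\|F(u)\|_{\HH^l}\lesssim_l\|u\|_{L^\infty}^{p-1}\|u\|_{\HH^l}$. It shows that the Schwartz solution extends to all of $I$.

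Since $(u-v)(-\frac\pi4)=W(-\frac\pi4)$, Proposition \ref{propW} gives \eqref{C1}. Next, $u-v=\chi_3\zeta+\rho+z+U$. The first three terms are $O(\Lambda^CN^{-1/20})$ in $X$, and the last one is $O(\Lambda^CN^{-1/2})$ in $L^2$. As $v$ is supported in $\{|x|\leq\Lambda\}$, the first bound of \eqref{C2} follows.

Finally, the triangle inequality gives $\|u(-\frac\pi4)\|_{\HH^l}\lesssim\Lambda^CN^{l+1/2}$ for $l=0,1$. The mass is conserved, and $b(-\frac\pi4)=0$. Since $|u|\lesssim\Lambda^C$ and $|\beta u|\lesssim A$,
\[
\frac d{dt}\Big(\frac12\|u\|_{\HH^1}^2+\frac b{p+1}\int|u|^{p+1}\Big)=\frac{b'}{p+1}\int|u|^{p+1}\lesssim\int|\beta u|^{p-2}|u|^3\lesssim\Lambda^CN^3.
\]
Therefore $\|u(t)\|_{\HH^1}\leq N^2=\Lambda^{2\nu}$. The proof of Theorem \ref{thm3} is complete. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec5}

We now construct the approximate solution. This is where the defocusing sign is essential.

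\subsection{A damped equation}
Let $\varphi\in\Sw$ and let $L$ be large. Set
\[
S=\e^{-H/L^2},\qquad M=L^{1/4},\qquad n=4(d^2+d+1).
\]
On $[0,\frac\pi4]$ we solve
\begin{equation}\label{damped}
i\partial_th-Hh=S\big((V-ia)v\big),\qquad h(0)=\varphi,
\end{equation}
where
\[
v=Sh,\qquad V=b|v|^{p-1},\qquad a=(V/M)^n.
\]
The operator $S$ maps $L^2$ continuously into $\Sw$, and
\begin{equation}\label{mass}
\frac d{dt}\|h\|_{L^2}^2=-2\Pi,\qquad\Pi:=\int a|v|^2dx.
\end{equation}
Hence \eqref{damped} has a solution in $\mathcal C^1([0,\frac\pi4];\Sw)$, and
\begin{equation}\label{vsmooth}
\|v(t)\|_{\HH^l}\lesssim_lL^l\qquad\text{for all }l\geq0.
\end{equation}
The residual of $v$ is
\begin{equation}\label{resid}
f=(i\partial_t-H)v-Vv=(S^2-1)(Vv)-iS^2(av).
\end{equation}

By Mehler's formula, $S^2=\e^{-c|x|^2}\e^{c'\Delta}\e^{-c|x|^2}$ with $c\sim c'\sim L^{-2}$, and $S$ has the same form. These operators are therefore contractions on all Lebesgue spaces. Comparing each of the three factors with the identity, we get
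\begin{equation}\label{S}
\|(S^2-1)\phi\|_{L^1}\lesssim L^{-1}\big(\|\nabla\phi\|_{L^1}+\|x\phi\|_{L^1}\big).
\end{equation}

\begin{lemm}\label{apriori}
On $[0,\frac\pi4]$ we have
\[
\|h\|_{\HH^1}^2+\int V|v|^2dx\lesssim1,\qquad V\lesssim L^{1/2},\qquad\|v\|_{L^2}^2=\|\varphi\|_{L^2}^2+O(L^{-1/4}).
\]
Moreover $\|f/\beta\|_{L^1((0,\pi/4)\times\R^d)}\lesssim L^{-1/4}$.
\end{lemm}

\begin{proof}
Let $q=n(p-1)$, and define
\begin{gather*}
\mathcal E=\frac12\|h\|_{\HH^1}^2+\frac1{p+1}\int V|v|^2,\qquad\mathcal R=\|(S^2-1)(av)\|_{L^1}\|Vv\|_{L^\infty},\\
\mathcal D_1=\int a\big(|\nabla v|^2+|xv|^2\big),\qquad\mathcal D_2=\int aV|v|^2.
\end{gather*}
Since $a$ is an increasing function of $|v|$, we have $\operatorname{Re}\la Hv,av\ra\geq\mathcal D_1$. Since $|\nabla a||v|\leq qa|\nabla v|$, we also have $|\operatorname{Im}\la Hv,av\ra|\leq q\mathcal D_1$. Using $b'\leq0$, we find
\begin{align*}
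\mathcal E'&\leq-\operatorname{Re}\la Hv,av\ra-\operatorname{Re}\la Vv,S^2(av)\ra\leq-\mathcal D_1-\mathcal D_2+\mathcal R,\\
\Pi'&\leq(q+2)\operatorname{Re}\big\la av,-iHv-iS^2(Vv)-S^2(av)\big\ra\leq(q+2)(q\mathcal D_1+\mathcal R).
\end{align*}
In the second line we used that $\la av,Vv\ra$ is real and that $S^2\geq0$. With $c_q=1/(2q(q+2))$, it follows that
\begin{equation}\label{lyap}
(\mathcal E+c_q\Pi)'+\tfrac12\mathcal D_1+\mathcal D_2\leq2\mathcal R.
\end{equation}

Initially $\mathcal E+\Pi\lesssim1$. Consider the largest interval starting at $0$ on which $\Pi\leq L$. By \eqref{vsmooth}, $\|\nabla v\|_{L^\infty}\lesssim L^{d+1}$. If $\|v\|_{L^\infty}\geq1$, then $|v|\geq\frac12\|v\|_{L^\infty}$ on a ball of radius $\gtrsim L^{-d-1}$. Hence $\|a\|_{L^\infty}\lesssim L^{d(d+1)}\Pi\leq L^{n/4}$, that is,
\[
\|V\|_{L^\infty}\lesssim L^{1/2}.
\]
This bound is obvious if $\|v\|_{L^\infty}\leq1$.

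Recall that $\beta|v|=V^{1/(p-1)}$. Distinguishing the cases $V\geq1$ and $V<1$, we get
\begin{equation}\label{weights}
\beta^{-2}a+\beta^{-1}a|v|\lesssim(a+M^{-n})|v|^2.
\end{equation}
By \eqref{S}, the Cauchy--Schwarz inequality and \eqref{weights},
\[
\mathcal R\lesssim L^{-1}\mathcal D_1^{1/2}\Big(\int\beta^{-2}a\Big)^{1/2}\|V\|_{L^\infty}^{\frac p{p-1}}\lesssim L^{-1/4}\mathcal D_1^{1/2}(1+\Pi)^{1/2}.
\]
Then \eqref{lyap} gives $(\mathcal E+c_q\Pi)'+\mathcal D_2\lesssim L^{-1/2}(1+\Pi)$. By Gronwall's lemma and continuity, we obtain for large $L$
\[
\sup_{[0,\pi/4]}(\mathcal E+\Pi)+\int_0^{\pi/4}\mathcal D_2\,dt\lesssim1.
\]
This proves the first two bounds.

Distinguishing the cases $V\geq M$ and $V<M$, we see that $a\leq(aV+V)/M$. Therefore
\begin{equation}\label{absorbed}
\int_0^{\pi/4}\Pi\,dt\lesssim M^{-1}=L^{-1/4}.
\end{equation}
The third bound follows from \eqref{mass}, \eqref{absorbed} and $\|v-h\|_{L^2}\leq L^{-1}\|h\|_{\HH^1}$.

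Finally, $\beta^{-1}V=V^{\frac{p-2}{p-1}}|v|\lesssim L^{1/2}|v|$. By \eqref{resid}, \eqref{S} and \eqref{weights},
\[
\beta^{-1}\|f\|_{L^1}\lesssim L^{-1/2}\int|v|\big(|\nabla v|+|xv|\big)+\Pi+M^{-n}\lesssim L^{-1/2}+\Pi.
\]
We conclude with \eqref{absorbed}.
\end{proof}

For $t\leq0$ we set $v(t)=\overline{v^*(-t)}$, where $v^*$ is obtained in the same way from $\bar\varphi$. The two definitions agree at $t=0$, where $v=S\varphi$. The bounds on $v$, $V$ and on the residual $f$ then hold on all of $I$.

\subsection{Application of Theorem \ref{thm3}}
Recall that $V=|\beta v|^{p-1}$. In a derivative of $V$, the undifferentiated factors contribute $O(1+V)$. By \eqref{vsmooth}, it follows that $V$ and $a$ are $O(L^C)$ in $\mathcal C^k(\R^d)$. So $f$ and $\partial_tv$ are $O(L^C)$ in $\HH^k$. The same argument with $k+d$ in place of $k$ bounds $\partial_tv$ in $\mathcal C^k$, hence $\partial_tV$ and $\partial_ta$ in $\mathcal C^k$, and then $\partial_tf$ in $\HH^k$. All these exponents depend only on $d$.

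Let $\Lambda=L^{C_1}$, where $C_1=C_1(d)\geq2$ is large. Put $\tilde\theta(x)=\theta(2x/\Lambda)$ and $\tilde v=\tilde\theta v$. The residual of $\tilde v$ is
\[
\tilde f=\tilde\theta f-[H,\tilde\theta]v+(\tilde\theta-\tilde\theta^p)bF(v).
\]
By \eqref{vsmooth}, the last two terms and $\tilde v-v$ are $O(L^{-l})$ in $\HH^k$ for every $l$. Hence $\tilde v$ satisfies \eqref{H1}, and $[\tilde f]\lesssim L^{-1/4}$.

If $|t|\geq\frac\pi4-\Lambda^{-2}$, then $\|\beta v\|_{\HH^k}\lesssim\Lambda^{-1}$. Since $\HH^k$ is an algebra, \eqref{resid} gives $\|f\|_{\HH^k}\lesssim\Lambda^{2-p}$. Thus \eqref{H2} holds as well, for $p\geq p_1$.

Define
\[
p_0=\max(p_1,\,40\nu C_1+1),\qquad s_0=(1+20\nu C_1)^{-1},
\]
and let $u_L$ be the solution which Theorem \ref{thm3} associates with $\tilde v$. We have
\[
\|u_L-\tilde v\|_{L^2}^2=\|u_L\|_{L^2}^2-\|\tilde v\|_{L^2}^2-2\operatorname{Re}\la u_L-\tilde v,\tilde v\ra.
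\]
By conservation of mass, Lemma \ref{apriori} and \eqref{C2}, the right-hand side varies by $O(L^{-1/4})$ on $I$. For $p\geq p_0$, \eqref{C1} therefore yields
\[
\sup_{t\in I}\|u_L-v\|_{L^2}^2\lesssim L^{\frac{2\nu C_1}{p-1}-\frac14}\leq L^{-1/5}.
\]
We interpolate with the $\HH^1$ bound in \eqref{C2}. For $0\leq s<s_0$ we obtain
\begin{equation}\label{close}
\sup_{t\in I}\|u_L-v\|_{\HH^s}\lesssim L^{-\frac{1-s}{10}+2\nu C_1s}\longrightarrow0\qquad\text{as }L\to\infty.
\end{equation}

It remains to pass to the limit in $v=v_L$. By Lemma \ref{apriori}, $v_L$ is bounded in $L^\infty(I;\HH^1)$, $bF(v_L)$ is bounded in $L^\infty(I;L^{(p+1)/p})$, and the residual tends to $0$ in $L^1(I\times\R^d)$. Along a sequence $L\to\infty$, the family $v_L$ is thus equicontinuous with values in $\HH^{-d}$.

The embedding $\HH^1\subset\HH^s$ is compact. By Ascoli's theorem, a subsequence converges in $\mathcal C(I;\HH^s)$, and almost everywhere, to a function $u$ with $u(0)=\varphi$. Then $bF(v_L)\to bF(u)$ weakly in $L^{(p+1)/p}(I\times\R^d)$, so $u$ is a weak solution of \eqref{nlsH}. Its energy is bounded by Fatou's lemma. Together with \eqref{close}, this proves Theorem \ref{thm2}. \qed

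\section{The equation without potential}\label{sec6}

As in \cite{Th}, we use the lens transform. For $t\in\R$, let $t_*=\frac12\arctan2t$ and
\[
\mathcal Lu(t,x)=(1+4t^2)^{-d/4}\,u\Big(t_*,\frac x{\sqrt{1+4t^2}}\Big)\,\e^{i\frac{t|x|^2}{1+4t^2}}.
\]
A direct computation gives $(i\partial_t+\Delta)\mathcal Lu=(1+4t^2)^{-1}\mathcal L\big((i\partial_t-H)u\big)$. Hence $\mathcal Lu$ solves the equation \eqref{nls} if and only if $u$ solves \eqref{nlsH} in the interior of $I$, with $\beta=(\cos2t)^{s_c}$. This function satisfies Assumption \ref{ass}, because $1<s_c<d/2$. Applying the same identity to linear solutions, we find
\begin{equation}\label{lens}
\e^{-it\Delta}(\mathcal Lu)(t)=\e^{it_*H}u(t_*).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{lens}, $\G$ is exactly the set of values $u(0)$ of the solutions $u\in\mathcal C(I;\Sw)$ of \eqref{nlsH}. The interval $I$ is compact and $\HH^d$ is an algebra. By continuous dependence and persistence of regularity, $\G$ is open in $\Sw$, even for the topology of $\HH^d$.

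Given $\varphi\in\Sw$, let $u_n$ and $u$ be as in Theorem \ref{thm2}. Then $\varphi_n=u_n(0)$ belongs to $\G$ and tends to $\varphi$ in $\HH^s$. This gives the density. By \eqref{lens},
\[
\sup_{t\in\R}\|\mathcal Lu_n-\mathcal Lu\|_{H^s}\lesssim\sup_{t\in I}\|u_n-u\|_{\HH^s}\longrightarrow0,
\]
and $\mathcal Lu$ is bounded in $H^1$. Finally,
\[
\|\mathcal Lu(t)\|_{L^{p+1}}^{p+1}=(\cos2t_*)^2\,b(t_*)\|u(t_*)\|_{L^{p+1}}^{p+1}
\]
is bounded as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Let $(\varphi_n)_{n\geq1}\subset\G$ be dense in $H^s$. Choose $0<r_n\leq1/n$ such that every Schwartz function within distance $r_n$ of $\varphi_n$ in $\HH^d$ belongs to $\G$. Let $(e_l)$ be the Hermite basis, and let $\sum_l\xi_le_l$ be a Schwartz function of norm $1$ in $\HH^d$, with all $\xi_l\neq0$.

Take independent random variables $n(\omega)$ and $g_l(\omega)$, where $\mathbb P(n(\omega)=j)=2^{-j}$ and the $g_l$ are uniform in the unit disc. Then
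\[
\varphi^\omega=\varphi_{n(\omega)}+r_{n(\omega)}\sum_l\xi_l\,g_l(\omega)\,e_l
\]
always belongs to $\G$. Its law charges every ball of $H^s$, and any finite family of its coefficients has a density.
\end{proof}

\appendix
\section{Proof of Lemma \ref{profile}}

\subsection*{The solutions $\Theta$}
Let $\hat\psi(\xi)=\xi^2\e^{-\xi^2}$, so that $\int\psi=0$. Let $\mathcal Y$ be the Banach space of those $\Theta\in\mathcal C(\R;\HH^3(\R))$ for which
\[
\|\Theta\|_{\mathcal Y}=\sup_\sigma\|\e^{-i\sigma\partial_\eta^2}\Theta(\sigma)\|_{\HH^3}<\infty.
\]
We have $\|\e^{i\sigma\partial_\eta^2}\phi\|_{L^\infty}\lesssim\la\sigma\ra^{-1/2}\|\phi\|_{\HH^1}$ and $\eta\,\e^{i\sigma\partial_\eta^2}=\e^{i\sigma\partial_\eta^2}(\eta-2i\sigma\partial_\eta)$. Thus, in the unit ball of $\mathcal Y$,
\[
|\Theta|\lesssim\env,\qquad\|\Theta\|_{W^{1,\infty}}\lesssim\la\sigma\ra^{-1/2},\qquad\|\Theta\|_{\HH^3}\lesssim\la\sigma\ra^3.
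\]
Consider a product of at least $\kappa$, and at most $p$, such functions or their conjugates. When it is differentiated at most three times, at most one factor receives two or more derivatives. Its $\HH^3$ norm is therefore $O(\la\sigma\ra^{3-(\kappa-1)/2})=O(\la\sigma\ra^{-6})$. After applying $\e^{-i\sigma\partial_\eta^2}$, the norm is $O(\la\sigma\ra^{-3})$.

It follows that the integral in the equation
\[
\Theta=\alpha\,\e^{i\sigma\partial_\eta^2}\psi-i\int_{-\infty}^\sigma\e^{i(\sigma-\sigma')\partial_\eta^2}F^\sharp(\Theta,\eps)\,d\sigma'
\]
is a continuous real polynomial map from $\mathcal Y\times\C$ to $\mathcal Y$, which vanishes to order $\kappa$ at $\Theta=0$. The implicit function theorem gives a solution $\Theta\in\mathcal Y$ which depends smoothly on small $(\alpha,\eps)$, and which is zero when $\alpha=0$. The bounds above, applied to $\Theta$ and to its derivatives with respect to the parameters, prove (i).

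\subsection*{The impulse does not vanish}
Since $F^\sharp(\cdot,0)=F$, we have $J(\e^{i\vartheta}\alpha,0)=\e^{i\vartheta}J(\alpha,0)$ for real $\vartheta$, and
\[
J(\alpha,0)=J_0|\alpha|^{p-1}\alpha+O(|\alpha|^{2p-1}),
\]
where
\[
J_0=\int_\R\mathfrak j(\sigma)\,d\sigma,\qquad\mathfrak j(\sigma)=\int_\R F(\e^{i\sigma\partial_\eta^2}\psi)\,d\eta.
\]
We claim that $J_0>0$. On the hyperplane $\{\sum_{l=1}^p(-1)^l\xi_l=0\}$, consider the positive measure with density $\prod_l\hat\psi(\xi_l)$. Let $\mathfrak m$ be its image under $\Omega=\sum_l(-1)^l\xi_l^2$. Up to a positive factor, $\mathfrak j$ is the Fourier transform of $\mathfrak m$. As $\mathfrak j\in L^1$, the measure $\mathfrak m$ has a continuous density, whose value at $0$ is a positive multiple of $J_0$.

The point $(1,3,1,3,4,1,\dots,1)$ lies on the hyperplane and satisfies $\Omega=0$. At this point $\prod_l\hat\psi(\xi_l)>0$. Its coordinates are not all equal, so the restriction of $\Omega$ to the hyperplane has a nonzero differential there. By the coarea formula, the density of $\mathfrak m$ is bounded below by a positive constant near $0$. This proves the claim.

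\subsection*{The function $\mathfrak c$}
Fix a nonzero $\theta_*\in\mathcal C_c^\infty((1,2);[0,1])$. Put
\[
c_*(g)=\alpha_0\,\theta_*(|g|)\frac g{|g|},\qquad K_\eps(g)=\int_0^\infty J\big(c_*(g/\lambda),\eps\big)\,d\lambda.
\]
Since $J(0,\eps)=0$, the map $K_\eps$ is well defined. It is positively homogeneous of degree one, and smooth in $(g,\eps)$ for $g\neq0$. By phase invariance, $K_0$ is the multiplication by
\[
K_0(1)=J_0\,\alpha_0^p\int_0^\infty\theta_*(1/\lambda)^p\,d\lambda+O(\alpha_0^{2p-1}),
\]
which is nonzero for small $\alpha_0$.

The map $K_\eps-K_0$ has Lipschitz constant $O(|\eps|)$ on $\C$. For small $\eps$, $K_\eps$ is therefore a bi-Lipschitz bijection of $\C$. Its inverse is homogeneous of degree one, and smooth in $(g,\eps)$ for $g\neq0$. Set $\mathfrak c(g,\eps)=c_*(K_\eps^{-1}g)$. This function has the required size, regularity and support. The left-hand side of \eqref{layer} equals $K_\eps(K_\eps^{-1}g)=g$, which proves (ii). \qed

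\end{document}
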